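\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{assumption}[definition]{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\bS}{\mathbf\Sigma}
\allowdisplaybreaks

\begin{document}
\title{The Aslamazov--Larkin correction to Landau diamagnetism\\ for the two-dimensional Fermi gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the orbital magnetic response of a two-dimensional gas of spin $1/2$ fermions with a weak regularized contact interaction, at low temperature and in the thermodynamic limit. Landau's diamagnetic term is accompanied by an explicit term of size $\lambda^3B^2/(T+\sqrt B)$, where $\lambda$ is the coupling constant. This confirms a prediction of von Oppen, Ullmo and Baranger that goes back to Aslamazov and Larkin. In particular, an arbitrarily weak repulsion can make the gas paramagnetic, although the field is not coupled to the spin.
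\end{abstract}

\tableofcontents

\section{Introduction and main result}

In 1930, Landau \cite{Landau} discovered that the orbital motion of free fermions is diamagnetic. Choose units in which $\hbar$, $2m$, the charge and the chemical potential equal $1$. In two dimensions, his result then says that the pressure of an ideal spin $1/2$ gas at temperature $T$ in a field $B$ obeys
\begin{equation}\label{eq:landau}
p(T,B)-p(T,0)\approx-\frac{B^2}{12\pi},\qquad B\ll T\ll1 .
\end{equation}
One might expect a weak interaction to change only the constant, and only slightly. Aslamazov and Larkin \cite{AL} argued in 1974 that pairs of particles with nearly opposite momenta give a separate contribution, even if the interaction is repulsive. For the clean two-dimensional gas, von Oppen, Ullmo and Baranger \cite{OUB} predicted that this contribution is of third order in the coupling, because a polygon needs three corners to enclose flux, and that it overwhelms \eqref{eq:landau} at low temperature.

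For independent particles the theory of orbital magnetism is well developed \cite{ABN,HS,BCS}. For interacting fermions in two dimensions without a field, convergent expansions are available for $|\lambda|\log(1/T)\le c$ \cite{DR,BGM}. They rest on the sector method of \cite{FMRT}, which uses conservation of momentum. The expansions that allow for a magnetic field, such as \cite{DS}, need a summable propagator. In the absence of a gap they require at least $|\lambda|\lesssim T$, whereas the predicted effect takes over only at $T\lesssim|\lambda|^3$. To our knowledge, neither the prediction nor the range of validity of \eqref{eq:landau} has been established. We obtain both for the following model.

Let $\Pi=-i\nabla-\frac B2x^\perp$ with $x^\perp=(-x_2,x_1)$, and let $h=\Pi^2$. We consider $h$ on a square $\Lambda$ of side $L$, with $BL^2\in2\pi\mathbb N_0$ and magnetic periodic boundary conditions. On the fermionic Fock space over $L^2(\Lambda;\mathbb C^2)$, with number operator $\mathcal N$, the Hamiltonian is
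\begin{equation}\label{eq:H}
H=d\Gamma(h)+\lambda\int_\Lambda dx\,\phi^*_{x\uparrow}\phi^*_{x\downarrow}\phi_{x\downarrow}\phi_{x\uparrow},
\qquad \phi_{x\sigma}=\int_\Lambda dy\,\xi(h)(x,y)\,a_{y\sigma}.
\end{equation}
There is no Zeeman term. The interaction is a contact interaction with an ultraviolet cutoff, as in \cite{DR}, written in a gauge-invariant way.

\begin{assumption}\label{ass}
The function $\xi\in C_c^\infty(\R;[0,1])$ equals $1$ on $[0,3]$.
\end{assumption}

We study the pressure
\begin{equation}\label{eq:p}
p(T,B)=\lim_{L\to\infty}\frac T{L^2}\log\operatorname{Tr}e^{-(H-\mathcal N)/T}.
\end{equation}
The correction to \eqref{eq:landau} is an integral over triangles. If $r_1,r_2,r_3$ are the sides, $s$ is half the perimeter and $\mathsf a$ is the area, we set
\begin{equation}\label{eq:F}
F(t)=\frac1{768\pi^3}\int_{\rm triangles}dr_1dr_2dr_3\,
\frac{\coth s}{\sinh r_1\sinh r_2\sinh r_3}\;\frac{1-\cos(2t\,\mathsf a/\pi^2)}{\mathsf a}.
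\end{equation}
This function is positive for $t>0$. It is asymptotic to a positive multiple of $t^2$ as $t\to0$, and of $t^{3/2}$ as $t\to\infty$; see the end of Section \ref{sec:AL}. Thus $T^3F(B/T^2)$ is comparable to $B^2/(T+\sqrt B)$.

\begin{theorem}[Aslamazov--Larkin correction]\label{thm}
Let $\xi$ satisfy Assumption \ref{ass} and let $\nu\ge2$. There are $c,C,\delta>0$ such that the following holds. Let $0<T\le c$ and $\ell=\log(1/T)$, let $\lambda$ be real with $|\lambda|\le c\ell^{-2}$, and let $T^\nu\le B\le T^{1+1/\nu}$. Then the limit \eqref{eq:p} exists at the fields $B$ and $0$, and
\begin{equation}\label{eq:main}
\Big|p(T,B)-p(T,0)+\frac{B^2}{12\pi}-\lambda^3T^3F\Big(\frac B{T^2}\Big)\Big|
\le C\big(|\lambda|\ell^5+T^\delta\big)B^2\Big(1+\frac{|\lambda|^3}{T+\sqrt B}\Big).
\end{equation}
\end{theorem}

Neither of the two terms depends on $\xi$. Suppose that $T\to0$ and $|\lambda|\ell^5\to0$, which permits temperatures below every power of $|\lambda|$. Then \eqref{eq:main} shows that Landau's formula holds if and only if $|\lambda|^3\ll T+\sqrt B$. If $T+\sqrt B\ll|\lambda|^3$, the response is much larger than \eqref{eq:landau}, and it is paramagnetic for $\lambda>0$. It is then proportional to $\lambda^3B^2/T$ for $B\ll T^2$, and to $\lambda^3B^{3/2}$ for $B\gg T^2$.

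The field may be any fixed power $T^\alpha$ with $\alpha>1$, but we do not take the limit $B\to0$ at fixed $T$. Nor do we treat the de Haas--van Alphen regime $B\gtrsim T$, or remove the cutoff. The powers of $\ell$ are not expected to be optimal.

The proof has two parts. We first analyze the Luttinger--Ward functional \cite{LW}, truncated at an order proportional to $\ell$. As in the magnetic perturbation theory of \cite{CN}, the gauge phase is factored out of every kernel. We then show that the truncated functional gives the true pressure up to a high power of $T$. This uses a multiscale analysis in the tradition of \cite{FMRT,DR,BGM}, with the tree expansion of \cite{SW} and the determinant bound of \cite{PS,DS}. Sectors are replaced by Gaussian wave packets, scaled as in \cite{CF}, which can follow the cyclotron motion.

\section{Key ingredients in the proof}

\noindent{\bf Notation.} Constants $c,C$ depend only on $\xi$ and $\nu$. We write $\beta=1/T$, $\zeta=\xi^2$, $x\wedge y=x^\perp\cdot y$ and $\jb u=1+|u|$. From now on $B$ is any number in $[0,T^{1+1/\nu}]$. We fix an integer $M\ge\nu+2$ and put
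\[
K=\lceil C_1\ell\rceil,\qquad \lambda_0=c_1\ell^{-2},
\]
where first $C_1$ is chosen large and then $c_1$ small. Sums $\sum'$ run over the Landau levels $h_n=B(2n+1)$ up to a fixed energy beyond the support of $\zeta$, and $\Delta x_n=x_{n+1}-x_n$.

\subsection{The Luttinger--Ward functional}

We first work in the plane. Imaginary time $\tau$ runs over $(-\beta/2,\beta/2]$, with antiperiodic boundary conditions and frequencies $\omega\in\pi T(2\Z+1)$. An operator is \emph{covariant} if its kernel has the form
\[
e^{-iB\,x\wedge y/2}X(y-x,\tau-\tau').
\]
We call the function or measure $X$ its \emph{profile} and write $|X|_p$ for the $L^p$ norm of the profile. The norm $|\cdot|_1$ is submultiplicative. Radial profiles correspond to functions of $h$, the value on the level $h_n$ being
\begin{equation}\label{eq:lag}
X_n=\int du\,X(u)\cL_n(B|u|^2/2),\qquad X(u)=\frac B{2\pi}\sum_nX_n\cL_n(B|u|^2/2).
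\end{equation}
Here $\cL_n(y)=e^{-y/2}L_n(y)$ is the Laguerre function. The time Fourier transform of $X_n$ is $\hat X_n(\omega)$. Propagators are taken left-continuous in $\tau$.

For $B=0$ one replaces $\frac B{2\pi}\sum_n$ by $\frac1{4\pi}\int dh$, the quotient $\Delta/2B$ by $\partial_h$, and $\cL_n$ by the Bessel function $J_0(\sqrt h|u|)$. With this convention, Sections \ref{sec:pre} and \ref{sec:RG} include $B=0$.

A vertex of \eqref{eq:H} has one incoming and one outgoing half-line for each spin. A connected graph is a \emph{skeleton} if at least four half-lines, external ones included, leave every nonempty proper subset of its vertices. Let $\lambda^k\Phi_k[G]$, $\lambda^k\bS_k[G]$ and $\lambda^k\Gamma_k[G]$ be the sums of the skeletons with $k$ vertices, propagator $G$, and $0$, $2$ and $4$ amputated legs. They carry the usual signs and symmetry factors, and $\Phi_k$ is taken per unit space-time volume. We put $\Phi=\sum_{k\le K}\lambda^k\Phi_k$, and define $\bS$ and $\Gamma$ likewise.

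For real $e$ let $\cF(e)=T\log(1+e^{-\beta e})$. If $a=e+S$, where $S$ is convolution with a measure in time and $|\hat S(\omega)|\le\frac12|i\omega+e|$, we extend $\cF$ along the segment from $e$ to $a$ by
\[
\cF'(a)x=\big((\partial_\tau+a)^{-1}x\big)(0^-).
\]
The derivatives of order at least two are those of $T\sum_\omega\log(i\omega+\hat a(\omega))$. The truncated Luttinger--Ward functional is
\begin{equation}\label{eq:LW}
\frac B\pi\sum_n\cF(a_n)-2\int\Sigma(du,d\tau)\,G(-u,-\tau)+\Phi[G],
\qquad a=h-\mu+\zeta(h)\Sigma ,
\end{equation}
for radial profiles $G$ and $\Sigma$. It is stationary when
\begin{equation}\label{eq:dyson}
G=\zeta(h)(\partial_\tau+a)^{-1},\qquad\Sigma=\bS[G].
\end{equation}
By \cite{LW}, its stationary value, as a formal power series in $\lambda$, agrees through order $K$ with the perturbation series of the pressure at chemical potential $\mu$.

We use the weights
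\[
\varpi=\jb u\jb{Tu}^M+|\tau|,\qquad\varpi'=\jb u^{3/2}\jb{Tu}^{M/2},
\]
and write $\|\Sigma\|=|\varpi\Sigma|_1$ and $\Sigma^0=\int\Sigma\,d\tau$. Let $\eta>0$ be a small constant.

\begin{definition}[Admissible self-energy]\label{def:adm}
A pair $(\Sigma,\mu)$ is admissible if $\Sigma$ is radial, $\|\Sigma\|\le\eta$, and $\mu=E+\Sigma^0_{n_0}$ for some real $E\in[\frac34,\frac54]$ and some $n_0$ with $|h_{n_0}-E|\le T$. We then write
\[
a=e+S,\qquad e=h-E,\qquad S=\zeta(h)\Sigma-\Sigma^0_{n_0},\qquad\cC=(\partial_\tau+e)^{-1}.
\]
\end{definition}

\begin{proposition}[The stationary point]\label{pro:dyson}
Let $\mu=1$ and let $|\lambda|\le\lambda_0$ be real. Then \eqref{eq:dyson} has a unique real radial solution with $\|\Sigma\|\le\eta$. It is admissible and satisfies
\begin{equation}\label{eq:Sigma}
|\varpi\Sigma|_1+|\varpi'\Sigma|_1\le C|\lambda|\ell .
\end{equation}
The value $P(B)$ of \eqref{eq:LW} at this solution is continuous on $[0,T^{1+1/\nu}]$. For $B>0$ it is locally Lipschitz, with
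\begin{equation}\label{eq:HF}
P'(B)=\partial_B\Big(\frac B\pi\sum_n\cF(a_n)\Big)+\partial_B\Phi[G],
\end{equation}
where both derivatives are taken at fixed profiles $\Sigma$ and $G$.
\end{proposition}

\subsection{Heuristic ideas}

The first term in \eqref{eq:HF} describes independent quasi-particles, and it yields Landau's formula. In the second term the field enters only through the flux enclosed by a graph.

At distances $R\le1/T$ the propagator has size $R^{-3/2}$. Vacuum skeletons of diameter $R$ therefore have total weight $R^{-3}$, up to logarithms, in every order. They enclose a flux of order $BR^2$, and so contribute $R^{-3}\min\{1,B^2R^4\}$ to the pressure difference. This is largest at $R=1/(T+\sqrt B)$, where it is of order $B^2/(T+\sqrt B)$. Graphs with one or two vertices enclose no flux. The leading term is thus a triangle traversed by a pair of particles, as observed in \cite{OUB}.

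Individual graphs are easy to bound. After the removal of two lines, a vacuum skeleton splits into two spanning trees, and the Cauchy--Schwarz inequality leaves only the quantity $|G|_2^2\approx\ell$. Since there are about $k!$ graphs of order $k$, this controls the orders $k\le K$ when $|\lambda|\ell^2$ is small, but it cannot prove convergence.

For convergence we integrate over energy shells one at a time. The only parts of the effective action that can grow under this flow have degree two or four, and for these the graphs of order at most $K$ supply good approximations. The exact flow separates from the approximate one by at most a constant factor per step. There are at most $\ell$ steps, while the defect of the approximation is of order $2^{-K}$. A large $C_1$ therefore keeps the two flows together.

\subsection{Main propositions and the proof of Theorem \ref{thm}}

In the next three propositions $(G,\Sigma)$ is the solution from Proposition \ref{pro:dyson}.

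\begin{proposition}[The Landau term]\label{pro:landau}
For $B>0$,
\[
\Big|\partial_B\Big(\frac B\pi\sum_n\cF(a_n)\Big)+\frac B{6\pi}\Big|\le CB\log(1/B)\big(|\lambda|\ell+T^{1/\nu}\big).
\]
\end{proposition}

\begin{proposition}[The Aslamazov--Larkin term]\label{pro:AL}
For $B>0$,
\[
\big|\partial_B\Phi[G]-\lambda^3TF'(B/T^2)\big|\le C\big(|\lambda|\ell^5+T^{1/30}\big)\frac{|\lambda|^3B}{T+\sqrt B}.
\]
\end{proposition}

\begin{proposition}[The remainder]\label{pro:RG}
For $B\ge0$ and real $|\lambda|\le\lambda_0/4$, the limit \eqref{eq:p} exists and $|p(T,B)-P(B)|\le CT^{2\nu+1}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm}]
By Proposition \ref{pro:RG} we may replace $p(T,B)-p(T,0)$ by $P(B)-P(0)$, at the cost $CT^{2\nu+1}\le CTB^2$. We integrate \eqref{eq:HF} from $0$ to $B$ and insert Propositions \ref{pro:landau} and \ref{pro:AL}. Since $\log(1/B)\le\nu\ell$, this gives \eqref{eq:main} with $\delta=\min\{1/30,1/(2\nu)\}$.
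\end{proof}

\noindent{\bf Organization of the paper.} Section \ref{sec:pre} contains the one-body estimates, the bounds on graphs and the proof of Proposition \ref{pro:dyson}. Propositions \ref{pro:landau}, \ref{pro:AL} and \ref{pro:RG} are proved in Sections \ref{sec:landau}, \ref{sec:AL} and \ref{sec:RG}.

\section{Preliminaries}\label{sec:pre}

\subsection{Laguerre functions and the propagator}

For $0\le j\le M+1$ let $\cL^j_n(y)=\sqrt{n!/(n+j)!}\,y^{j/2}e^{-y/2}L^{(j)}_n(y)$, always evaluated at $y=B|u|^2/2$, and put
\[
\nabla^jX_n=\sqrt{(n+1)\cdots(n+j)}\,(2/B)^{j/2}\Delta^jX_n .
\]
The prefactor is comparable to $h_n^{j/2}B^{-j}$. For $B=0$, the function $\cL^j_n$ becomes $J_j(\sqrt h|u|)$. The identities $(n+1)\cdots(n+j)\Delta^jL_n=(-y)^jL_n^{(j)}$ and $L^{(j)}_n=L^{(j+1)}_n-L^{(j+1)}_{n-1}$ turn \eqref{eq:lag} into
\begin{equation}\label{eq:moments}
|\nabla^jX_n|\le\int du\,|u|^j|\cL^j_n||X(u)|,\qquad
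|u|^j|X(u)|\le\frac B{2\pi}\sum_n|\nabla^jX_n||\cL^j_n|.
\end{equation}
The classical estimates of \cite{AW} (see \cite[Lemma 1.5.3]{Th}) imply
\[
|\cL^j_n|\le C\min\big\{1,\,y^{-1/4}(1+|4n-y|)^{-1/4}\big\}\le C\min\big\{1,\,|u|^{-1/2}(B+|h_n-B^2|u|^2/4|)^{-1/4}\big\}.
\]
For $|u|\le1/B$ the singularity on the right lies at $h_n\le1/4$, away from $E$. For $|u|\ge1/B$ we have $T|u|\ge|u|^{1/(\nu+1)}$, hence $\jb{Tu}^{M/2}\ge|u|^{1/2}$. In both cases
\begin{equation}\label{eq:sum}
B{\sum_n}'\frac{|\cL^j_n|}{\sqrt{h_n}\,(|e_n|+T)}\le C\ell\min\big\{1,\jb u^{-1/2}\jb{Tu}^{M/2}\big\}.
\end{equation}

\begin{lemma}[Bounds on the propagator]\label{lem:G}
Let $(\Sigma,\mu)$ be admissible, $G=\zeta(h)(\partial_\tau+a)^{-1}$ and $d=|\omega|+|e_n|$. Then $|\hat S_n(\omega)|\le C\|\Sigma\|d$, and
\[
|G|_2^2\le C\ell,\qquad|G-\zeta(h)\cC|_2\le C\|\Sigma\|\sqrt\ell,\qquad|\varpi G|_\infty+|\varpi'G|_\infty\le C\ell .
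\]
For two admissible pairs, $|G-\tilde G|_\infty\le C\ell\,(|\Sigma-\tilde\Sigma|_1+|\mu-\tilde\mu|)$.
\end{lemma}

\begin{proof}
We have $|\hat\Sigma_n(\omega)-\Sigma^0_n|\le\|\Sigma\||\omega|$. By \eqref{eq:moments}, $|\Sigma_n^0-\Sigma^0_{n_0}|\le C\|\Sigma\||\sqrt{h_n}-\sqrt{h_{n_0}}|$. Since also $1-\zeta(h_n)\le C|e_n|$, the bound on $\hat S$ follows. For small $\eta$, the quantity $A_n=i\omega+\hat a_n(\omega)$ thus has modulus comparable to $d$. Now
\[
T\sum_\omega d^{-2}\le\frac C{|e_n|+T},\qquad B{\sum_n}'\frac1{|e_n|+T}\le C\ell .
\]
Plancherel's theorem gives the two $L^2$ bounds, and the resolvent identity gives the last claim. It also gives $|(\partial_\tau+a_n)^{-1}(\tau)|\le1+C/(|e_n|+T)$, hence $|G|_\infty\le C\ell$.

A step $2\pi T$ in $\omega$ changes $A_n^{-1}$ by at most $CTd^{-2}$, so $|\tau G|_\infty\le C\ell$. For $1\le j\le M+1$ we have $|u|^j\le T^{1-j}\varpi$. Hence $|\nabla^jA_n|\le CT^{1-j}$ in the range of $\sum'$, and Leibniz' rule yields $|\nabla^jA_n^{-1}|\le CT^{1-j}d^{-2}$. Therefore
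\[
|\nabla^jG_n(\tau)|\le CT^{1-j}/(|e_n|+T).
\]
We insert this in \eqref{eq:moments} with $j=1$ and $j=M+1$, and use \eqref{eq:sum}.
\end{proof}

\subsection{Bounds on skeleton graphs}

Nash-Williams' theorem \cite{NW} states that a multigraph is a union of two forests if every nonempty set of $m$ vertices spans at most $2m-2$ lines.

\begin{lemma}[Two spanning trees]\label{lem:trees}
Take a skeleton with $k$ vertices and $0$, $2$ or $4$ legs, and mark any $2$, $1$ or $0$ of its lines, respectively. Let the line $l$ carry a profile $G_l$. With one vertex held fixed,
\begin{equation}\label{eq:CS}
\int\prod_l|G_l|\le\prod_{l\ \rm marked}|G_l|_\infty\prod_{l\ \rm unmarked}|G_l|_2 .
\end{equation}
If $|\lambda|\le\lambda_0$ is complex and $|G|_2^2,|\tilde G|_2^2\le C\ell$, then $\Gamma[G]$ has $L^1$ norm at most $C|\lambda|$ with one leg held fixed, and
\begin{equation}\label{eq:skel}
|\bS[G]-\bS[\tilde G]|_1\le C|\lambda||G-\tilde G|_\infty,\qquad
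|w\bS[G]|_1\le C|\lambda||wG|_\infty\quad(w=\varpi,\varpi').
\end{equation}
\end{lemma}

\begin{proof}
There are $2k-2$ unmarked lines, and by definition a proper set of $m$ vertices spans at most $2m-2$ lines. The unmarked lines thus form two spanning trees. The Cauchy--Schwarz inequality between the two trees gives \eqref{eq:CS}.

The symmetry factors of the graphs of order $k$ add up to at most $C^kk!$. For the difference in \eqref{eq:skel} we telescope and mark the line carrying $G-\tilde G$. For the weighted bound we join the two legs by a path. The weight of the total displacement is at most $k^C$ times the largest weight of a line on the path, and we mark that line. Finally, $\sum_{k\le K}C^kk!\,|\lambda|^k\ell^{k-1}\le C|\lambda|$, because $\lambda_0K\ell$ is small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:dyson}]
The real radial profiles with $\|\Sigma\|\le\eta$ form a complete metric space for $|\cdot|_1$. Each of them is admissible with $\mu=1$, since $h_n-1+\Sigma^0_n$ changes sign near $h_n=1$, in steps of size at most $3B\le T$. The profile $\bS[G]$ is radial by rotation invariance. It is real because a reflection conjugates the phase of a graph. By Lemmas \ref{lem:G} and \ref{lem:trees}, the map $\Sigma\mapsto\bS[G]$ preserves our space and has Lipschitz constant $C|\lambda|\ell\le1/2$. This gives existence, uniqueness and \eqref{eq:Sigma}.

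At fixed $T$, the map is locally Lipschitz in $B>0$. Indeed $G$ involves finitely many Landau levels, and the $B$-derivative of the phase of a graph is at most quadratic in the lengths of its lines, hence controlled by $\varpi$. So $\Sigma$ is locally Lipschitz in $B$ for $|\cdot|_1$, and $G$ for $|\cdot|_2+|\cdot|_\infty$. By Lemma \ref{lem:trees}, the functional \eqref{eq:LW} is smooth in these norms. It is stationary, and its middle term does not depend on $B$ at fixed profiles. This proves \eqref{eq:HF}.

As $B\to0$ at fixed $T$ and $\Sigma$, the sums over $n$ converge to integrals, $\cL_n$ converges to $J_0$, and the phases converge to $1$. The bounds of Lemma \ref{lem:G} are uniform in $B$. By dominated convergence the contraction, its fixed point and $P$ are continuous at $B=0$.
\end{proof}

\subsection{Gaussian wave packets}

A time-independent covariant operator equals $\int du\,X(u)U(u)$, where
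\[
U(u)=e^{iu\cdot\Pi},\qquad(U(u)\psi)(x)=e^{-iB\,x\wedge u/2}\psi(x+u).
\]
This formula also defines it on the torus, and identities between functions of $\Pi$ remain true there. By Mehler's formula, for $\operatorname{Re}s>0$ the operator $e^{-sh}$ has the profile
\begin{equation}\label{eq:mehler}
g_s(u)=\frac B{4\pi\sinh Bs}\,e^{-\frac B4\coth(Bs)|u|^2},\qquad|g_s|_1\le1+\frac{|\operatorname{Im}s|}{\operatorname{Re}s}.
\end{equation}
For $\chi\in C_c^\infty$, we can write $\chi(h)$ as a superposition of the operators $e^{(it-1)h}$. Hence $|\chi(h)|_1$ is bounded in terms of the support and the $C^3$ norm of $\chi$.

For $0<s\le1/B$ and $k\in\R^2$ let $Q_k^s=e^{-s(\Pi-k)^2}$. Its profile is $e^{-ik\cdot u}g_s(u)$, and $g_s(u)$ is proportional to $e^{-|u|^2/4\tilde s}$ with $\tilde s=\tanh(Bs)/B\in[s/2,s]$.

\begin{lemma}[Wave packets]\label{lem:Q}
The following holds with absolute constants.
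\begin{itemize}
\item[(a)] $\int d_sk\,(Q^s_k)^2=1$, where $d_sk=\frac{\sinh 2Bs}{\pi B}dk$ is comparable to $s\,dk$.
\item[(b)] The profile of $Q^{s'}_{k'}Q^s_k$ is bounded by $Ce^{-c\min(s,s')|k-k'|^2}$ times a probability density that does not depend on $k,k'$.
\item[(c)] $Q^s_kU(u)e^{ith}=YQ^{s/2}_{gk}$, where $g$ is a rigid motion depending only on $u,t$, and $Y$ is covariant with $|Y|_1\le1+2|t|/s$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows by integrating the profile over $k$. In (b), a Gaussian integral shows that the modulus of the profile is
\[
(g_s*g_{s'})(u)\exp\Big(-\frac{\tilde s\tilde s'}{\tilde s+\tilde s'}\big|k-k'+\tfrac B2u^\perp\big|^2\Big).
\]
We use $|p+q|^2\ge\frac12|p|^2-|q|^2$ and $B^2\tilde s\tilde s'\le\tanh^21<1$. For (c), note that conjugation by $U(u)$ translates $k$ and conjugation by $e^{ith}$ rotates it. So we can take $Y=U(u)e^{ith}Q^{s/2}_{gk}$. Up to a phase and a factor $U(u')$, this is $e^{(it-s/2)(\Pi-gk)^2}$, and \eqref{eq:mehler} applies.
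\end{proof}

\section{The Landau term}\label{sec:landau}

\begin{proof}[Proof of Proposition \ref{pro:landau}]
Let $m_n$ be the largest total variation in time of $\nabla^j\Sigma_{n'}$ with $j\le2$ and $|n'-n|\le1$. By \eqref{eq:moments}, \eqref{eq:sum} and \eqref{eq:Sigma},
\begin{equation}\label{eq:mn}
B{\sum_n}'\frac{m_n}{\sqrt{h_n}(|e_n|+T)}\le C|\lambda|\ell^2 .
\end{equation}
Put $\mathcal Dx_n=\frac12[(n+1)\Delta x_n+n\Delta x_{n-1}]$. The recurrence for Laguerre polynomials reads $y\cL_n'=\mathcal D\cL_n$. At fixed profile we therefore have $B\partial_B\Sigma_n=\mathcal D\Sigma_n$, and clearly $B\partial_Bh_n=\mathcal Dh_n$. With $\zeta_n=\zeta(h_n)$, this gives $B\partial_Ba_n=\mathcal Da_n+\varrho_n$, where
\[
\varrho_n=\big(h_n\zeta'(h_n)-\mathcal D\zeta_n\big)\Sigma_n-\tfrac12\big[(n+1)\Delta\zeta_n\Delta\Sigma_n-n\Delta\zeta_{n-1}\Delta\Sigma_{n-1}\big].
\]
The remainder $\varrho_n$ vanishes near the Fermi level and has total variation at most $CB^2m_n$. By \eqref{eq:mn}, $|\sum_n\cF'(a_n)\varrho_n|\le CB|\lambda|\ell^2$. Up to this error, a summation by parts shows that the derivative in question equals
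\begin{equation}\label{eq:trap}
\frac1\pi\sum_n(n+1)\Big[\frac{\cF'(a_n)+\cF'(a_{n+1})}2\Delta a_n-\cF(a_{n+1})+\cF(a_n)\Big].
\end{equation}

The bracket is the error of the trapezoidal rule, so it involves only $\cF'''$. With $A_n=i\omega+\hat a_n(\omega)$ and $x_n=\Delta A_n$, it equals $T\sum_\omega\psi(x_n/A_n)$, where
\[
\psi(z)=\frac z2+\frac z{2(1+z)}-\log(1+z)=\frac{z^3}6+O(z^4).
\]
Comparing power series, we find constants $c_j$, with $c_2=1/12$, such that
\[
\psi(z)=\sum_{j=2}^Mc_jz^j\big(1-(1+z)^{-j}\big)+O(z^{M+2}).
\]
By \eqref{eq:moments} and \eqref{eq:Sigma},
\begin{equation}\label{eq:xn}
|x_n-2B|\le C|\lambda|\ell\,B/\sqrt{h_n},\qquad n|x_n-x_{n-1}|\le CBm_n .
\end{equation}
In particular $|x_n/A_n|\le C(B/T+\sqrt B)\le CT^{1/\nu}$. The term $O(z^{M+2})$ contributes at most $C(B/T)^M+CB^2\le CB^2/T$ to \eqref{eq:trap}, because $B/T\le B^{1/(\nu+1)}$. A second summation by parts turns the other terms into
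\begin{equation}\label{eq:parts}
\frac1\pi\sum_{j=2}^Mc_j\sum_nT\sum_\omega\frac{(n+1)x_n^j-nx_{n-1}^j}{A_n^j}.
\end{equation}
Beyond the support of $\zeta$, the sums over $\omega$ are derivatives of the Fermi function $f(e)=(1+e^{\beta e})^{-1}$. They are exponentially small, so there is no boundary term and we may pass to $\sum'$.

For $j=2$ the numerator is $x_n^2+n(x_n+x_{n-1})(x_n-x_{n-1})$. By \eqref{eq:xn} it differs from $4B^2$ by at most $CB^2(|\lambda|\ell/h_n+m_n/\sqrt{h_n})$. By Lemma \ref{lem:G}, $A_n=(i\omega+e_n)(1+O(|\lambda|\ell))$. Using \eqref{eq:mn}, we see that this term equals
\[
\frac{B^2}{3\pi}{\sum_n}'T\sum_\omega\frac1{(i\omega+e_n)^2}=\frac{B^2}{3\pi}{\sum_n}'f'(e_n)=-\frac B{6\pi}+O(B^2/T),
\]
up to $CB|\lambda|\ell\log(1/B)$. The same estimates bound the sum of absolute values for $j=2$ by $CB\log(1/B)$. The terms with $j\ge3$ in \eqref{eq:parts} are smaller by a factor $CT^{1/\nu}$.
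\end{proof}

\section{The Aslamazov--Larkin term}\label{sec:AL}

\begin{proof}[Proof of Proposition \ref{pro:AL}]
Write $t_B=T+\sqrt B$, so that $t_B\le2\sqrt T$.

\medskip\noindent{\bf Graphs of general order.} The phases of the lines of a vacuum graph multiply to $e^{-iB\mathsf A}$, where $\mathsf A=\frac12\sum_lx_l\wedge y_l$ and $x_l,y_l$ are the ends of the line $l$. This sum is translation invariant, since every vertex has as many incoming as outgoing lines. By reflection symmetry we may replace the phase by $\cos(B\mathsf A)$.

Let $R\ge1$ be dyadic, and consider the configurations in which the longest line has $R\le\jb u<2R$. Then $|\mathsf A|\le Ck^2R^2$. A skeleton has no bridge, so for $k\ge2$ the longest line lies on a cycle, and a second line has $\jb u\ge R/k$. We mark these two lines in \eqref{eq:CS} and use $|G|\le C\ell/\varpi'$. The contribution of such configurations to $|\partial_B\Phi_k|$ is at most
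\begin{equation}\label{eq:R}
C^kk!\,\ell^{k+1}\,R^{-3}\jb{TR}^{-2}\cdot R^2\min\{1,BR^2\}.
\end{equation}
The sum over $R$ is at most $C^kk!\,\ell^{k+1}B/t_B$. The orders $4\le k\le K$ thus contribute at most $C\lambda^4\ell^5B/t_B$. For $k=1,2$ we have $\mathsf A=0$.

For $k=3$, each spin runs along a $3$-cycle, so
\[
\Phi_3=-\frac1{3!}\int\big(G_{12}G_{23}G_{31}+G_{13}G_{32}G_{21}\big)^2,
\]
where $G_{ij}$ is the full kernel. The mixed term carries no phase. Placing the vertices at $0,u,w$, with sides $r_1=|u|$, $r_2=|w|$, $r_3=|u-w|$, we get
\begin{equation}\label{eq:third}
\partial_B\Phi_3=\frac13\int du\,dw\,(u\wedge w)\sin(B\,u\wedge w)\int_{\tau_1+\tau_2+\tau_3=0}\ \prod_{i=1}^3G(r_i,\tau_i)^2 .
\end{equation}

\medskip\noindent{\bf Reduction to large free triangles.} We replace the six factors $G$, one at a time, by $G^0=\zeta(h)\cC$. Every side carries two lines, so the difference can be left unmarked. By Lemma \ref{lem:G}, the total error is at most $C|\lambda|\ell^5B/t_B$.

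Next we restrict all three sides to the interval $[R_0,R_1]$, where
\[
R_0=T^{1/25}/t_B,\qquad R_1=T^{-1/25}/t_B .
\]
By \eqref{eq:R}, triangles with a side longer than $R_1$ contribute at most $C\ell^4T^{1/25}B/t_B$. If a side is shorter than $R_0$, the last factor in \eqref{eq:R} improves to $BR^2\min\{R_0,R\}^2$. The sum over $R$ is then at most $C\ell^4BR_0$, which is the same bound.

\medskip\noindent{\bf Asymptotics of the free propagator.} For $0<\tau<\beta$ the symbol of $G^0$ is $\zeta(h)\,c(h-E)$, with $c(e)=e^{-\tau e}/(1+e^{-\beta e})$. The function $c$ has total variation at most $2$, and $|\partial_e^jc|\le C_j(|e|+T)^{-j}$. Hence
\[
G^0=\int dt\,\hat g(t)\,g_{1-it},\qquad|\hat g(t)|\le C_j\jb t^{-1}\jb{Tt}^{-j}\quad\text{for all }j,
\]
with $\hat g$ independent of $B$. For $|t|\le1/B$, the profile \eqref{eq:mehler} differs from its value at zero field by at most $CB^2(\jb t+r^2)$. For larger $t$ both profiles are bounded, and the tail of $\hat g$ has mass at most $CB^2$. So setting the field to zero in $G^0$ changes it by at most $CB^2(1/T+\ell r^2)$.

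At zero field, $G^0=\frac1{2\pi}\int dk\,kJ_0(kr)\zeta(k^2)c(k^2-E)$. Let $k_F=\sqrt E$ and $q=k-k_F$. A smooth cutoff $\chi(q)$ near $q=0$ costs $O(r^{-3})$. We insert the asymptotic expansion of $J_0$. Its corrections cost $O(r^{-5/2})$, after one integration by parts. The function
\[
\chi(q)\sqrt k\,c(2k_Fq+q^2)-\sqrt{k_F}\,c(2k_Fq)
\]
has a second derivative of $L^1$ norm at most $C\ell$. Since $\int de\,e^{-ze}/(1+e^{-\beta e})=\pi T/\sin(\pi Tz)$, the zero-field propagator is within $C\ell r^{-5/2}$ of
\[
G^{\rm as}(r,\tau)=\frac T{\sqrt{8\pi k_Fr}}\operatorname{Re}\frac{e^{i(k_Fr-\pi/4)}}{\sin\pi T(\tau-ir/2k_F)} .
\]
Altogether $|G^0-G^{\rm as}|\le C\ell\,t_B^2T^{-2/25}$ on $[R_0,R_1]$. There $|G^{\rm as}|\le Cr^{-3/2}$ and $|G^{\rm as}|_2^2\le C\ell$. We replace $G^0$ by $G^{\rm as}$, marking the difference and a line on the longest side. The error is at most
\[
C\ell^4\,t_B^2T^{-2/25}\,BR_1^{5/2}\le C\ell^4\,T^{1/4-9/50}\,B/t_B .
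\]

\medskip\noindent{\bf The oscillating terms.} In terms of the sides, $du\,dw=4\pi r_1r_2r_3\,dr/|u\wedge w|$ and $|u\wedge w|=2\mathsf a$. Expanding the three squares, we obtain a sum of integrals
\[
\int dr\,e^{2ik_F\sigma\cdot r}\sin(2B\mathsf a)\,b_\sigma(r),\qquad\sigma\in\{0,\pm1\}^3 .
\]
Here $|b_\sigma|\le CR_0^{-4}$ and $|\nabla b_\sigma|\le CR_0^{-5}$, because $T^2|\sin\pi T(\tau-ir/2k_F)|^{-2}\le C/(r^2+\tau^2)$ for $|\tau|\le\beta/2$. As a function of one side, the area increases and then decreases. Hence $\sin(2B\mathsf a)$ has supremum and total variation at most $CBR_1^2$. If $\sigma_i\ne0$, an integration by parts in $r_i$ bounds the integral by $CBR_1^5R_0^{-5}\le CT^{1/10}B/t_B$.

\medskip\noindent{\bf The main term.} For $k_F=1$, the non-oscillating part of $(G^{\rm as})^2$ is
\[
\frac{T^2}{8\pi r(\cosh\pi Tr-\cos2\pi T\tau)}=\frac T{8\pi r\sinh\pi Tr}\;T\sum_{m\in\Z}e^{-\pi T|m|r+2\pi imT\tau}.
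\]
The time integral in \eqref{eq:third} then equals
\begin{equation}\label{eq:kernel}
T\coth(\pi Ts)\prod_{i=1}^3\frac T{8\pi r_i\sinh\pi Tr_i}\le\frac{Ce^{-cTr_{\max}}}{r_{\min}^2\,r_{\max}^5}.
\end{equation}
For general $k_F$, this expression and its $k_F$-derivative obey the same bound. As $k_F=1+O(|\lambda|\ell)$, we may set $k_F=1$ and drop the restriction on the sides, at the cost $C(|\lambda|\ell+\ell T^{1/25})B/t_B$. Rescaling the sides by $\pi T$ shows that what remains is $\partial_B[T^3F(B/T^2)]$. The proposition follows by adding the errors.
\end{proof}

The bound \eqref{eq:kernel} also justifies dominated convergence in $F(t)/t^2$ as $t\to0$. After rescaling the sides by $\sqrt t$, it does the same for $F(t)/t^{3/2}$ as $t\to\infty$. This gives the asymptotics stated after \eqref{eq:F}.

\section{The remainder}\label{sec:RG}

\subsection{Proof outline of Proposition \ref{pro:RG}}

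Denote the given real coupling by $\lambda_*$, and fix the values $E$ and $n_0$ that belong to its solution. For complex $|\lambda|\le\lambda_0$ we solve \eqref{eq:dyson} with $\mu=E+\Sigma^0_{n_0}$. All radial $\Sigma$ with $\|\Sigma\|\le\eta$ are then admissible, so the contraction argument for Proposition \ref{pro:dyson} applies. It gives holomorphic functions $\Sigma(\lambda)$, $G(\lambda)$, $\mu(\lambda)$, which satisfy \eqref{eq:Sigma} and are real for real $\lambda$. By uniqueness they reduce to the original solution at $\lambda_*$; in particular $\mu(\lambda_*)=1$. After a bounded dilation we may assume that $E=1$ and that $\xi=1$ on $[0,2]$.

Grassmann integrals will serve as notation for perturbation series. Let $p_L(\lambda)$ be the pressure on the torus at chemical potential $\mu(\lambda)$. Moving $\Sigma$ into the covariance, we have, as formal power series,
\begin{equation}\label{eq:Z}
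p_L=\frac B\pi\sum_n\cF(a_n)+\frac T{L^2}\log\int d\mu_G\,e^{-W^{(0)}},\qquad
W^{(0)}=\lambda\int\bar\phi_\uparrow\bar\phi_\downarrow\phi_\downarrow\phi_\uparrow-\bar\phi\,\Sigma\,\phi .
\end{equation}

Let $r$ be a large absolute constant, $\theta_j=r^{-j}$ and $\eps_j=\theta_j^2$. Let $J\le\ell$ be the largest integer with $\eps_J\ge T$. We choose a partition of unity $\chi_0,\dots,\chi_J$ in the variable $e$, with $\chi_j$ smooth on the scale $\eps_j$. We require $|e|\le\eps_j$ on the support of $\chi_j$ if $j>0$, and $|e|\ge\eps_{j+1}/2$ if $j<J$. Put $G_j=\chi_j(e)G$, and define $\cR_jW$, which has no constant term, and the number $z_j(W)$ by
\[
\int d\mu_{G_j}(\psi)\,e^{-W(\phi+\psi)}=e^{z_j(W)-(\cR_jW)(\phi)},\qquad W^{(j+1)}=\cR_jW^{(j)} .
\]

Write $W_{2m}$ for the antisymmetric kernel of degree $2m$. Each leg $q$ has a position $x_q$, a time, a spin, and a charge $\kappa_q=\pm1$ that distinguishes $\bar\phi$ from $\phi$. On legs with $\kappa_q=-1$, operators act by their transposes. All our kernels have total charge zero, and they are invariant under time translations and magnetic translations:
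\begin{equation}\label{eq:inv}
W_{2m}(x_1+a,\dots,x_{2m}+a)=e^{-\frac{iB}2\sum_q\kappa_qx_q\wedge a}\,W_{2m}(x),\qquad a\in\mathbb L=\tfrac{2\pi}{BL}\Z^2 .
\end{equation}
For $B=0$ we take $\mathbb L=2\pi\Z^2$. For large $L$, the dual lattice $\mathbb L^*$ has spacing at least $1$.

\begin{definition}[Norms]
The norm $\|W_{2m}\|_0$ is obtained by fixing the variables of one leg, integrating $|W_{2m}|$ over those of the other legs, and taking the supremum over the fixed leg and its variables. For $j\ge1$ let $s=1/\eps_j$ and $w_j(k)=e^{-||k|-1|/\theta_j}$. We define $\|W_{2m}\|_j$ in the same way from the kernel
\[
\prod_qw_j(k_q)\,\big(Q^s_{k_1}\otimes\dots\otimes Q^s_{k_{2m}}\big)W_{2m},
\]
where $k_q$ is a further variable of the leg $q$, with measure $d_sk_q$. For a constant $C_0$ we set
\[
\|W\|_j^-=\sum_{m\ge1}C_0^m\theta_j^{3m-5}\|W_{2m}\|_j,\qquad\|W\|_j^+=\sum_{m\ge1}(16C_0)^m\theta_j^{3m-5}\|W_{2m}\|_j .
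\]
\end{definition}

In the next three lemmas $L$ is large, depending on $T$ and $B$.

\begin{lemma}[Integration of one scale]\label{lem:step}
There is $C_0=C_0(r)$ such that the series for $\cR_jW$ and $z_j(W)$ converge for $\|W\|_j^+\le1$ and $|\lambda|\le\lambda_0$. They are holomorphic in $(\lambda,W)$, and $|z_j(W)|\le C\beta L^2$. The linear part $\mathcal E_j$ of $\cR_j$ is the identity plus terms that lower the degree, and
\[
\|\mathcal E_jW\|_j^-\le\|W\|_j^+,\qquad\|\cR_jW-\mathcal E_jW\|^-_j\le(\|W\|_j^+)^2 .
\]
\end{lemma}

\begin{lemma}[Change of scale]\label{lem:scale}
There is a constant $A\ge1$, independent of $r$ and $C_0$, such that for $i<j$
\[
\|W_{2m}\|_j^+\le A^m\,r^{(3-m)(j-i)}\,\|W_{2m}\|_i^- .
\]
\end{lemma}

We write $W\simeq\tilde W$ if the Taylor coefficients in $\lambda$ of $W-\tilde W$, up to order $K$, tend to zero in norm as $L\to\infty$.

\begin{lemma}[Kernels of degree two and four]\label{lem:low}
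For $1\le j\le J$ there are kernels $V_2^{(j)}\simeq W_2^{(j)}$ and $V_4^{(j)}\simeq W_4^{(j)}$, holomorphic in $|\lambda|<\lambda_0$ and vanishing at $\lambda=0$, such that
\[
\|V^{(j)}_2+V_4^{(j)}\|_j^+\le C\lambda_0\ell .
\]
Moreover, the Taylor coefficients of $p_L$ converge to those of the perturbation series in the plane.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{pro:RG}]
We take $r\ge2A^4$. Define an approximate flow by $V^{(0)}=W^{(0)}$ and
\[
V^{(j+1)}=V_2^{(j+1)}+V_4^{(j+1)}+\big(\cR_jV^{(j)}\big)_{\ge6},
\]
where the subscript selects the degrees. Let $\vartheta=C\lambda_0\ell$ bound $\|W^{(0)}\|_0^+$ and the norms in Lemma \ref{lem:low}. We claim that $\|V^{(j)}\|_j^+\le2\vartheta$ for all $j$.

Suppose this holds up to the index $j$, and let $y_i=\|V^{(i)}_{\ge8}\|_i^+$. Lemmas \ref{lem:step} and \ref{lem:scale} give $y_{i+1}\le\frac12(y_i+4\vartheta^2)$, hence $y_i\le4\vartheta^2$ for $i\le j+1$. The term of degree six created in step $i$ has $\|\cdot\|_i^-$ norm at most $y_i+4\vartheta^2$. We transfer it directly to the scale $j+1$ by Lemma \ref{lem:scale}, and obtain
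\[
\|V^{(j+1)}\|_{j+1}^+\le\vartheta+4\vartheta^2+8A^3J\vartheta^2\le2\vartheta ,
\]
since $J\vartheta\le Cc_1$. This proves the claim.

By the same two lemmas, $\cR_j$ maps the unit ball of $\|\cdot\|_j^+$ holomorphically into a ball of fixed radius for $\|\cdot\|^+_{j+1}$. By Cauchy's estimate it has a fixed Lipschitz constant $A_1\ge2$ on the ball of radius $1/2$, and it preserves the relation $\simeq$. Induction and Lemma \ref{lem:low} give $V^{(j)}\simeq W^{(j)}$. The defect $\cR_jV^{(j)}-V^{(j+1)}$ is therefore $\simeq0$, and it is bounded for $|\lambda|<\lambda_0$. For $|\lambda|\le\lambda_0/2$ its norm is thus at most $C2^{-K}+o(1)$ as $L\to\infty$. For such $\lambda$ we obtain inductively that the exact flow exists and satisfies
\[
\|W^{(j)}-V^{(j)}\|_j^+\le A_1^j\big(C2^{-K}+o(1)\big)\le\tfrac14\qquad(j\le J),
\]
provided $C_1$ and $L$ are large.

Summing the numbers $z_j(W^{(j)})$ in \eqref{eq:Z}, we see that $p_L$ extends holomorphically to $|\lambda|<\lambda_0/2$ and is bounded there by $C\ell$. The partition function is holomorphic too, so this extension is the true pressure for real $\lambda$. By Vitali's theorem, $p_L$ converges as $L\to\infty$. The value of \eqref{eq:LW} along our family is holomorphic and bounded by $C\ell^2$. It has the same Taylor polynomial of degree $K$ as the limit. At $|\lambda_*|\le\lambda_0/4$ the two differ by at most $C\ell^22^{-K}\le CT^{2\nu+1}$, if $C_1$ is large.
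\end{proof}

\subsection{Proof of Lemma \ref{lem:step}}

\noindent{\bf An algebra of operators.} Let $\cA_0$ be the algebra of covariant operators with the norm $|\cdot|_1$. For $j\ge1$ let $\cA_j$ consist of the operators
\[
\int\mathfrak m(du,dt,d\tau)\,U(u)e^{ith}e^{-\tau\partial_\tau},
\]
normed by the infimum of $\int(1+\eps_j|t|)\,d|\mathfrak m|$. Since $e^{ith}$ normalizes the family $U(u)$, this is a Banach algebra. The norms decrease with $j$. Suppose that $g$ is supported in $|e|\le2\eps_j$ and that $|\nabla^ig|\le\eps_j^{-i}$ for $i\le3$. Fourier inversion in $n$ represents $g(h)$ with a density bounded by $C\eps_j\jb{\eps_jt}^{-3}$. Hence
\begin{equation}\label{eq:symbol}
\|g(h)\|_{\cA_j}\le C .
\end{equation}

Let $\tilde\chi_j$ be a cutoff of the same type as $\chi_j\zeta$ that equals $1$ on the support of $\chi_j\zeta$. We apply \eqref{eq:symbol} at each time, or the remark after \eqref{eq:mehler} if $j=0$. The thermal kernel decays like $e^{-|e||\tau|}$, and $\beta\le C/\eps_J$. So
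\[
\|\tilde\chi_j\cC\|_{\cA_j}\le C/\eps_j,\qquad\|e\tilde\chi_j\cC\|_{\cA_j}\le C .
\]
We claim that $\|S\tilde\chi_j\cC\|_{\cA_j}\le C\|\Sigma\|$. This is clear for $j=0$. For $j\ge1$ write $\Sigma=\Sigma^0+\partial_\tau\Sigma^1$ with $|\Sigma^1|_1\le\|\Sigma\|$. The second part is covered by $\partial_\tau\cC=1-e\cC$. We split the profile of $\Sigma^0$ at $|u|=1/\eps_j$. The outer piece has $L^1$ norm at most $\eps_j\|\Sigma\|$. By \eqref{eq:moments}, the inner piece minus $\Sigma^0_{n_0}$ has $i$-th differences $\nabla^i$ bounded by $C\|\Sigma\|\eps_j^{1-i}$, $0\le i\le3$, on the support of $\tilde\chi_j$. So \eqref{eq:symbol} proves the claim. It follows that
\begin{equation}\label{eq:Gj}
G_j=\chi_j\zeta\,\cC R_j,\qquad\|R_j\|_{\cA_j}\le2,\qquad\|G_j\|_{\cA_j}\le C/\eps_j,\qquad|G_j|_\infty\le C\eps_j ,
\end{equation}
where $R_j=(1+S\tilde\chi_j\cC)^{-1}$. The last bound uses $|\cC_n(\tau)|\le1$ and \eqref{eq:lag}.

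\medskip\noindent{\bf Wave packets on the Fermi circle.} Let $j\ge1$, $\theta=\theta_j$, $s=1/\eps_j$ and $Q_k=Q_k^s$. With $\mathcal O=\{||k|-1|\le A_0\theta\}$, put
\[
\Theta=\int_{\mathcal O}d_sk\,Q_k^2 .
\]
By rotation invariance, $\Theta$ is a function of $h$. For a unit vector $\varphi$ in the level $n$, the probability measure $\langle\varphi,Q_k^2\varphi\rangle d_sk$ has the characteristic function $\cL_n(B|u|^2/2)g_{2s}(u)/g_{2s}(0)$. We expand it to fourth order, using
\[
\cL_n(B|u|^2/2)=1-\tfrac14h_n|u|^2+\tfrac1{64}(h_n^2+B^2)|u|^4-\dots
\]
This shows that $(|k|^2-1)^2$ has mean at most $C\theta^2$ when $|e_n|\le\theta$. By Chebyshev's inequality, $\Theta_n\ge1/2$ for these $n$ if $A_0$ is a large absolute constant. We take $r\ge2A_0$. By \eqref{eq:moments}, $|\nabla^i\Theta|\le C\theta^{-1-i}\le C\eps_j^{-i}$ for $i\ge1$. Therefore $\|\Theta^{-2}G_j\|_{\cA_j}\le C/\eps_j$, and
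\begin{equation}\label{eq:lift}
G_j=\int_{\mathcal O\times\mathcal O}d_sk\,d_sk'\,Q_k\,G_{kk'}\,Q_{k'},\qquad G_{kk'}=Q_k\Theta^{-2}G_jQ_{k'} .
\end{equation}
Thus a contraction with $G_j$ is a contraction of the variables $(x,\tau,k)$ with $G_{kk'}$. On $\mathcal O$ the weights $w_j$ are comparable to $1$. By Lemma \ref{lem:Q}(b,c), the row and column $L^1$ norms of the new covariance are at most $\alpha=C_0\theta^{-2}$.

\medskip\noindent{\bf The determinant bound.} The expectation $\langle\varphi,Q_k^2\varphi\rangle$ does not depend on the direction of $k$. We average over the direction and use the Schur test with Lemma \ref{lem:Q}(b), which bounds it by $C\theta$ on $\mathcal O$. Hence
\[
\|\chi_j^{1/2}\Theta^{-1}Q_k\delta_x\|^2\le CB\sum_n\chi_j(e_n)\,\theta\le C\theta^3 .
\]
This holds in the plane, and so on large tori. We use the following bound from \cite{PS} and \cite[Appendix]{DS}. For the thermal propagator $\cC$ of any self-adjoint operator,
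\[
\big|\det\langle f_a,\cC(\tau_a-\tau_b')g_b\rangle\big|\le\prod_a4\|f_a\|\|g_a\| .
\]
By \eqref{eq:Gj}, $R_j$ is a superposition of unitaries and time shifts with bounded total mass, and the determinant is linear in each column. So an $N\times N$ determinant of the covariance $G_{kk'}$ is at most $\gamma^{2N}$, where $\gamma^2=C_0\theta^3$. Tensoring with unit vectors shows that the entries may also be multiplied by those of a positive semidefinite matrix with unit diagonal. For $j=0$, both bounds hold for $G_0$ itself.

\medskip\noindent{\bf The tree expansion.} The tree formula (see \cite{SW}) writes the truncated expectation of $p\ge2$ copies of $W$ as a sum over trees on $\{1,\dots,p\}$. Each line of the tree is one contraction. The remaining contractions form a determinant of the kind just considered, averaged with respect to a probability measure.

Give each external leg the weight $\gamma$, and integrate along the tree from the leaves to the fixed leg. Each line gives a factor $\alpha$. A vertex of degree $2m$ with $d$ tree lines gives $d!\binom{2m}d(2\gamma)^{2m-d}\|W_{2m}\|_j$. There are $(p-2)!/\prod_a(d_a-1)!$ trees with given degrees $d_a$, and $\sum_ad_a=2(p-1)$. Moreover
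\[
\sum_dd\binom{2m}d\gamma^d(2\gamma)^{2m-d}\le(4\gamma)^{2m},\qquad\alpha\gamma^{2m-2}=C_0^m\theta^{3m-5}.
\]
Hence the term of order $p$ has $\|\cdot\|_j^-$ norm at most $(\|W\|_j^+)^p/(p(p-1))$. The term $p=1$ is bounded in the same way, without a tree. For $z_j$ we fix a contracted leg instead, and integrate over its variables at the end. This produces a factor $C\beta L^2\theta^{-1}\gamma^2/\alpha\le C\beta L^2$. \qed

\subsection{Proof of Lemma \ref{lem:scale}}

We first extract an approximate conservation of momentum from \eqref{eq:inv}. We have
\[
\Big(\bigotimes_qQ^s_{k_q}\Big)W_{2m}(x)=\int du\,\prod_qg_s(u_q)\;e^{-i\sum_q\kappa_q(k_q\cdot u_q+\frac B2x_q\wedge u_q)}\,W_{2m}(x+u).
\]
Shift all $u_q$ by the same $a\in\mathbb L$. By \eqref{eq:inv}, the factors other than $g_s$ are multiplied by $e^{-ip\cdot a}$, where
\[
p=\sum_q\kappa_qk_q+z,\qquad z=z(x,u)=B\sum_q\kappa_q(x_q+u_q/2)^\perp .
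\]
We average over $a$ with weights proportional to $g_s(a)$, and apply Poisson summation to the Gaussian $g_s(a)\prod_qg_s(u_q+a)$. This gives
\begin{equation}\label{eq:cons}
\Big|\Big(\bigotimes_qQ^s_{k_q}\Big)W_{2m}(x)\Big|\le\int\pi(du)\,\rho\Big(\sum_q\kappa_qk_q+z\Big)|W_{2m}(x+u)|,
\quad\rho(p)=\sum_{p'\in\mathbb L^*}e^{-\frac{s|p+p'|^2}{6m}} .
\end{equation}
Here $\pi$ is a positive measure of mass at most $1$. Neither $\pi$ nor $z$ depends on the momenta.

Now let $i\ge1$, $s=1/\eps_i$ and $s'=1/\eps_j$. By Lemma \ref{lem:Q}(a),
\[
Q^{s'}_{k'}=\int d_sk\;Q^{s'/2}_{k'}\,\big(Q^{s'/2}_{k'}Q^s_k\big)\,Q_k^s .
\]
We use this on every leg. To the first factors we apply \eqref{eq:cons}, and to the middle ones Lemma \ref{lem:Q}(b). The resulting averages over positions do not increase the norm. It remains to integrate the function
\[
\rho\Big(\sum_q\kappa_qk_q'+z\Big)\prod_qw_j(k_q')\,e^{-c|k_q-k_q'|^2/\theta_i^2}.
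\]
Note that $w_j(k')^{1/2}\le w_i(k')\le w_i(k)e^{|k-k'|/\theta_i}$.

For the fixed leg we obtain $Cw_i(k)$ times a Gaussian in $k$ of bounded $d_sk$-mass. For one other leg we integrate $k'$ against $\rho$, which gives $Cm\,w_i(k)$. For each of the remaining $2m-2$ legs, the factor $w_j^{1/2}$ and the Gaussian confine $k'$ to an area $C\theta_i\theta_j$, which gives $C(\theta_i/\theta_j)w_i(k)$. Hence
\[
\|W_{2m}\|_j\le C^m(\theta_i/\theta_j)^{2m-2}\|W_{2m}\|_i
\]
with an absolute constant. For $i=0$ the same bound follows directly from \eqref{eq:cons}. Multiplying by $(16C_0)^m\theta_j^{3m-5}$ proves the lemma. \qed

\subsection{Proof of Lemma \ref{lem:low}}

\noindent{\bf Construction in the plane.} Let $G_{<j}=\sum_{i<j}G_i$. The formal series $W^{(j)}$ is the sum of the connected amputated graphs with lines $G_{<j}$ and vertices $W^{(0)}$. In the plane, summing the self-energy insertions gives
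\begin{equation}\label{eq:resum}
W_2^{(j)}=DX,\qquad W_4^{(j)}=X^{\otimes4}\,\Gamma[XG_{<j}],\qquad X=(1+G_{<j}D)^{-1},
\end{equation}
through order $K$, where
\begin{equation}\label{eq:D}
D=\bS[XG_{<j}]-\bS[G].
\end{equation}

We solve \eqref{eq:D} for radial $D$ in a ball $|D|_1\le C\lambda_0\eps_j$. On this ball \eqref{eq:Gj} gives $\|X\|_{\cA_j}\le2$, so $|XG_{<j}|_2^2\le C\ell$. It also gives
\[
|XG_{<j}-G|_\infty\le\sum_{i\ge j}|G_i|_\infty+|G_{<j}|_2\,|D|_1\,|XG_{<j}|_2\le C\eps_j+C\ell|D|_1 .
\]
By \eqref{eq:skel}, the right side of \eqref{eq:D} preserves the ball and has Lipschitz constant $C\lambda_0\ell$. The solution is holomorphic in $\lambda$ and vanishes at $\lambda=0$. We define $V_2^{(j)}$ and $V_4^{(j)}$ as the periodizations of the expressions in \eqref{eq:resum}.

\medskip\noindent{\bf The norms.} By Lemma \ref{lem:Q}(b,c), $\|V_2^{(j)}\|_j\le C\|DX\|_{\cA_j}\le C\lambda_0\eps_j$, as required. For $V_4^{(j)}$ we write each $X$ as a superposition of operators $U(u)e^{ith}$ and time shifts. We apply Lemma \ref{lem:Q}(c), then \eqref{eq:cons}, and the bound on $\Gamma$ from Lemma \ref{lem:trees}. The rotations preserve $w_j$, and the translations only change $z$. With $\theta=\theta_j$, we find
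\[
\|V_4^{(j)}\|_j\le C\lambda_0\theta^{-6}\sup_z\sum_{p'\in\mathbb L^*}I(z+p'),\qquad
I(z)=\int\prod_{q=1}^3w_j(k_q)\,dk_q\;e^{-c|k_1+k_2+k_3+z|^2/\theta^2}.
\]
For $|z|\ge4$ we have $I(z)\le Ce^{-c|z|/\theta}$. It thus suffices to show $I\le C\theta^5\ell$, which gives $\theta\|V_4^{(j)}\|_j\le C\lambda_0\ell$.

Let $|z|\ge1/2$. All functions involved are radial, and $|\hat w_j(y)|\le C\theta\jb y^{-1/2}$. Hence
\[
I(z)\le C\theta^5\int dy\,\jb y^{-3/2}\,|J_0(|z||y|)|\,e^{-c\theta^2|y|^2}\le C\theta^5\ell .
\]
Let $|z|<1/2$. Up to an error $Ce^{-c/\theta}$, we may assume that all $|k_q|$ are within $1/20$ of $1$ and that $|k_1+k_2+k_3+z|\le1/20$. Then $p=k_1+k_2$ has $0.4\le|p|\le1.6$. For such $p$, the map $k_1\mapsto(|k_1|,|p-k_1|)$ is at most two-to-one, with Jacobian bounded below. The integrals over $k_1$, $p$ and $k_3$ give $C\theta^2$, $C\theta^2$ and $C\theta$.

\medskip\noindent{\bf Comparison with the torus.} A Taylor coefficient of $W^{(j)}$, or of the last term in \eqref{eq:Z}, is a finite sum of connected graphs. At fixed $T$, their vertices are integrable and their lines are bounded by a multiple of $\jb u^{-3}$. Lift such a graph to the plane along a spanning tree. We obtain the periodization of the planar graph, except that each line outside the tree is summed over its translates by $L\Z^2$. The sum over the nonzero translates is uniformly bounded and tends to zero pointwise. By dominated convergence, the difference from the planar graph tends to zero in $\|\cdot\|_0$, or per unit volume for a vacuum graph. By Lemma \ref{lem:scale}, it also tends to zero in $\|\cdot\|_j$. \qed

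\end{document}
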